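\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tr}{\operatorname{tr}}

\title{Multi-Pass Streaming Space Complexity of\\ All Functions of $k$ Variables on Tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A table with $n$ rows and $k$ columns arrives one entry at a time, in arbitrary order and without deletions. Given a nonnegative function $g$, we study the space needed to approximate $\sum_{i=1}^n g(x_{i1},\dots,x_{ik})$. Coordinatewise distances and aggregates over key joins have this form. We define a parameter $\Phi$, the value of a convex program, and show for every fixed $k$ and every $g$ that two passes and $\tilde O(\Phi/\epsilon^2)$ bits give a $(1\pm\epsilon)$-approximation, while any $\alpha$-approximation in $p$ passes needs $\tilde\Omega(\Phi^{1/4}/(p\sqrt\alpha))$ bits. This is a zero-one law for functions of several variables with no exceptional class. It says that, up to a polynomial, no algorithm does better than a linear sketch followed by a lookup pass.

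The known reductions from streaming algorithms to linear sketches do not apply when each entry is written once. Two-party communication cannot prove the lower bound, and neither can $k$-party communication with one column per party. We prove instead that every small-space algorithm on such streams, for any problem, is close to a linear combination of characters with small total weight.
\end{abstract}

\section{Introduction}\label{sec:intro}

Alon, Matias, and Szegedy~\cite{ams} asked which functions of a stream's frequencies can be estimated in small space. For sums $\sum_i g(f_i)$, Braverman and Ostrovsky~\cite{bo} and Braverman and Chestnut~\cite{bc} treated monotone $g$. Braverman, Chestnut, Woodruff, and Yang~\cite{bcwy} then classified nearly all functions of one variable, and pointed to functions of several variables as the natural generalization. Guha and Indyk~\cite{gi} had asked for a characterization of the sketchable distances, and a coordinatewise distance $\sum_i g(x_i,y_i)$ is already a sum in two variables.

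Less is known for several variables. Guha, Indyk, and McGregor~\cite{gim} ruled out many divergences when the vectors are built by increments. Some of these become sketchable when each coordinate arrives in one piece, which is called the aggregate model~\cite{akmvv}. Pettie and Wang~\cite{pw} showed that every L\'evy exponent on $\R^k$ has a small turnstile sketch, and conjectured that a method built on these exponents captures all tractable sums.

We classify all nonnegative functions of any fixed number of variables in the aggregate model, for algorithms with two or more passes. The function may be partial, and the values of the variables may be arbitrary labels with no arithmetic. Even so, the tractable functions turn out to be exactly those that admit a linear sketch after the values of each column are suitably encoded.

For turnstile streams, linearity can be explained by the theorem of Li, Nguyen, and Woodruff~\cite{lnw} and its later versions~\cite{hly,jly}. Those arguments update each coordinate many times. Kallaugher and Price~\cite{kp} showed that their conclusion can fail, with an exponential gap, on short streams. In our model each entry is written once and nothing cancels.

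The usual reductions from communication complexity also fall short. Suppose each row is a triple $(x,y,z)$ from a fixed nonabelian group, and we must check that $xyz$ is the identity in every row. However the entries are divided between two players, one equality test solves the problem. We show that a streaming algorithm nevertheless needs polynomial space. We also give a problem with six columns that needs polynomial space although it is easy for six players holding one column each.

Our lower bounds come from a structure theorem for streaming algorithms, which may be of independent interest. Its analytic core is an inverse theorem for the product test of Harrow and Montanaro~\cite{hm}, or equivalently for the swap norm of Bhangale, Khot, Liu, and Minzer~\cite{bklm}, at very small acceptance probabilities.

\subsection{Applications}

\subsubsection{Aggregates over Joins}
Suppose $k$ relations share a primary key and their tuples arrive interleaved. Summing an expression over their join is our problem, with one column per relation. The zero-one law decides which expressions can be estimated in small space.

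\subsubsection{Sketchable Distances}
For $k=2$ our parameter is the value of a semidefinite program. A distance $\sum_i g(x_i,y_i)$ is tractable exactly when, at each threshold, $g$ is close to a squared Euclidean distance $\|A(x)-B(y)\|^2$ (Proposition~\ref{prop:two}). This answers the question of Guha and Indyk for coordinatewise distances in the multi-pass aggregate model.

\subsubsection{Integrity Constraints}
Checking that every row satisfies a fixed constraint takes either $O(\log n)$ bits or polynomial space, and integer linear algebra decides which (Corollary~\ref{cor:relation}).

\subsection{Problem Definition}

A \emph{record} is an element of $\{0,1,\dots,M\}^k$, where the value $0$ marks a missing entry. Let $\calD$ be a set of permitted records that contains the empty record $\mathbf 0$. We write $\G$ for the class of functions $g:\calD\to\{0\}\cup[1,M]$ with $g(\mathbf 0)=0$. A \emph{table} is $X=(x_1,\dots,x_n)\in\calD^n$, and $g(X)=\sum_i g(x_i)$. We call $i\in[n]$ a \emph{key}. A \emph{stream} for $X$ lists the triples $(i,j,x_{ij})$ with $x_{ij}\neq0$, once each, in any order. We assume $n\ge k\ge 2$ and $M\geq 2$, and write $\ell=\log(nM)$.

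\begin{definition}
An algorithm \emph{$\alpha$-approximates $g$-SUM} if, on every stream, its output lies in $[g(X)/\alpha,\ \alpha g(X)]$ with probability at least $2/3$. A $(1\pm\epsilon)$-approximation is defined in the same way.
\end{definition}

All passes see the same order. Space is the number of bits carried from one update to the next. Algorithms may consult read-only data that depend only on $g$ and $n$. Our algorithms pay for their random seeds, while our lower bounds allow free randomness.

\subsection{Organization}
Section~\ref{sec:results} states the results, and Section~\ref{sec:prelim} defines $\Phi$ and collects background. Section~\ref{sec:law} contains the algorithm, the structure theorem, and the lower bound. Section~\ref{sec:special} treats special cases and the role of the arrival order. Appendix~\ref{app:product} proves the inverse theorem.

\section{Our Results}\label{sec:results}

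A linear sketch of a table assigns a phase to every possible entry and adds up the phases that it sees. It can find a row with $g(x_i)\ge T$ if such rows tend to have large phases while the other rows together contribute little noise. The parameter $\Phi=\Phi(g,n)\in[1,n]$ is the noise level of the best choice of phases at the worst threshold $T$. Definition~\ref{def:phi} makes this precise.

\subsection*{A Zero-One Law for All Functions}

\begin{theorem}\label{thm:bounds}
There is an absolute constant $C$ such that the following hold for every $g\in\G$.
\begin{enumerate}
\item For $0<\epsilon\le1/2$, there is a two-pass $(1\pm\epsilon)$-approximation algorithm for $g$-SUM that uses $O(k\Phi\epsilon^{-2}\ell^5)$ bits.
\item If an algorithm $\alpha$-approximates $g$-SUM in $p$ passes and $s$ bits, then
\[ ps\ \ge\ \frac{\Phi^{1/4}}{\sqrt\alpha\,(C\ell)^k}. \]
This holds even if the columns arrive one after another, each as two runs of increasing keys.
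\end{enumerate}
\end{theorem}

\begin{theorem}[Zero-One Law]\label{thm:law}
Fix $k$, let $M\le n^{O(1)}$, and let $g=g_n\in\G$ be any sequence of functions. The following are equivalent.
\begin{enumerate}
\item $\Phi(g,n)=n^{o(1)}$.
\item For all $\epsilon$, two passes and $n^{o(1)}\epsilon^{-2}$ bits give a $(1\pm\epsilon)$-approximation to $g$-SUM.
\item Some algorithm gives an $n^{o(1)}$-approximation in $n^{o(1)}$ passes and $n^{o(1)}$ bits.
\end{enumerate}
The same is true with $\log^{O(1)}n$ in place of $n^{o(1)}$ throughout.
\end{theorem}

For a record $x$, let $[x]\in\Z^{kM}$ be the indicator vector of the set $\{(j,x_j):x_j\ne0\}$.

\begin{corollary}\label{cor:relation}
Fix $k$, $M$, and $\mathbf 0\in P\subseteq\calD$, and consider the problem of deciding whether all rows lie in $P$. If no $q\in\calD\setminus P$ has $[q]$ in the integer span of $\{[x]:x\in P\}$, then one pass and $O(\log n)$ bits suffice. Otherwise $ps=\Omega(n^{1/4}/\log^k n)$.
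\end{corollary}

The structure theorem behind these lower bounds is Theorem~\ref{thm:structure}. It is not specific to sums.

Two things remain open. The bounds in Theorem~\ref{thm:bounds} are polynomially related but do not match. Also, we do not characterize $(1\pm\epsilon)$-approximation in a single pass, which in the one-variable setting requires a further condition~\cite{bcwy}.

\section{Preliminaries}\label{sec:prelim}

Write $e(t)=\exp(2\pi\sqrt{-1}\,t)$. Let $\Theta\cong(\R/\Z)^{kM}$ be the group of maps
\[ \theta(x)=\theta_1(x_1)+\dots+\theta_k(x_k),\qquad \theta_j:\{0,\dots,M\}\to\R/\Z,\quad \theta_j(0)=0 . \]
These are exactly the homomorphisms $\Z^{kM}\to\R/\Z$, evaluated at $[x]$. Put $c_\theta(x)=1-\cos2\pi\theta(x)$. Following~\cite{pw}, a \emph{L\'evy exponent} is a function $\psi(x)=\int c_\theta(x)\,d\nu(\theta)$, where $\nu$ is a finite nonnegative measure on $\Theta$.

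\begin{definition}\label{def:phi}
For $T>0$ let $w_T(x)=\max\{g(x)/T,\,1/n\}$. Call $x\in\calD$ \emph{heavy} if $g(x)\geq T$ and \emph{light} otherwise. Let $\Phi_T$ be the infimum of all $K\ge1$ for which some L\'evy exponent satisfies
\[ \psi(x)\ge1\ \text{ for all heavy }x,\qquad \psi(x)\le Kw_T(x)\ \text{ for all light }x . \]
Set $\Phi(g,n)=\sup_{T>0}\Phi_T$.
\end{definition}

Haar measure gives $\psi(x)=1$ for all $x\neq\mathbf 0$, so $\Phi\le n$. In the other direction, the short linear combinations studied in~\cite{bcwy} remain an obstruction.

\begin{proposition}\label{prop:short}
If $q$ is heavy and $[q]=\sum_x a_x[x]$ with integers $a_x$ and light $x$, then $\Phi_T\ge\big(\sum_x|a_x|\sqrt{w_T(x)}\big)^{-2}$.
\end{proposition}
\begin{proof}
The number $\sqrt{\psi(x)/2}$ is the $L^2(\nu)$ norm of $|\sin\pi\theta(x)|$, and $|\sin\pi t|$ is even and subadditive. Hence $1\le\sqrt{\psi(q)}\le\sum_x|a_x|\sqrt{Kw_T(x)}$.
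\end{proof}

\subsection{Duality, the Product Test, and Approximate Degree}

When no good exponent exists, duality gives a Poincar\'e inequality. Such inequalities were used for two-party lower bounds by Andoni, Jayram, and P\u{a}tra\c{s}cu~\cite{ajp} and by Andoni, Krauthgamer, and Razenshteyn~\cite{akr}.

\begin{lemma}\label{lem:dual}
If $1\le K<\Phi_T$, then there are a probability distribution $\eta$ on heavy records and weights $\lambda(x)\ge0$ on light records such that $\sum_x\lambda(x)w_T(x)\le1/K$ and
\[ \E_\eta c_\theta\le\sum_x\lambda(x)c_\theta(x)\qquad\text{for all }\theta\in\Theta . \]
\end{lemma}
\begin{proof}
The L\'evy exponents form a convex cone in $\R^\calD$. It is disjoint from the convex set $U$ of vectors that are at least $1$ on heavy records and at most $Kw_T$ on light records. So some nonzero linear functional is nonpositive on the cone and nonnegative on $U$. Considering the unbounded directions of $U$, its coefficients are $\eta(x)\ge0$ on heavy records and $-\lambda(x)\le0$ on light records. At the vertex of $U$ we get $\sum\eta(x)\ge K\sum\lambda(x)w_T(x)$. Since $w_T>0$ and the functional is nonzero, $\sum\eta(x)>0$. Normalize this sum to $1$.
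\end{proof}

Let $u$ be a vector in a tensor product of $n$ complex Hilbert spaces, each of dimension at most $d$. For $S\subseteq[n]$, let $\rho^u_S$ be the partial trace of $uu^*$ over the factors outside $S$. Its eigenvalues are the squared singular values of $u$, viewed as a matrix across the cut $(S,S^c)$. Define
\[ \mathsf P(u)=\E_S\tr\big((\rho^u_S)^2\big),\qquad S\subseteq[n]\text{ uniformly random}. \]
For a unit vector this is the acceptance probability of the product test~\cite{hm}. It is also the fourth power of the swap norm~\cite{bklm}. We prove the following in Appendix~\ref{app:product}.

\begin{theorem}\label{thm:product}
There is $A=O(\log(nd))$, with $A\geq6$, such that for every unit vector $u$ there are unit vectors $\phi_1,\dots,\phi_n$ with
$|\langle u,\phi_1\otimes\dots\otimes\phi_n\rangle|^2\ge(\mathsf P(u)/2)^A$.
\end{theorem}

The dimension-free analyses of the test~\cite{hm,bjw} cannot give such a bound when $\mathsf P(u)\le1/2$, because a maximally entangled pair has $\mathsf P>1/2$ and squared overlap $1/d$. The inverse theorem of~\cite{bklm} covers small $\mathsf P$, but over fixed alphabets and with a loss exponential in $1/\mathsf P$. We need a quasi-polynomial loss.

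Finally, we use one result as a black box.

\begin{theorem}[Nisan and Szegedy~\cite{ns}]\label{thm:ns}
There is $c_0>0$ such that every real polynomial within $0.4$ of the OR function on all of $\{0,1\}^R$ has degree at least $c_0\sqrt R$.
\end{theorem}

\section{The Zero-One Law}\label{sec:law}

\subsection{Our Techniques}

The algorithm follows the plan of~\cite{bcwy}: find the heavy keys in the first pass and read their records in the second. We find them with a CountSketch~\cite{ccf} whose counters lie in $\R/\Z$.

For the lower bound, we present each column in two runs, dividing the keys between the runs at random and independently for each column. Once the memory contents at the ends of the runs are fixed, the algorithm's dependence on a column factors across a random cut. By Theorem~\ref{thm:product}, an average of such functions is close to a combination of functions that factor across all keys. Those are the characters computed by linear sketches.

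This approximation is made one column at a time, so it is valid on every input distribution with nearly the right column marginals. That matters because heavy records never occur in the noise, although each of their entries does. We plant heavy records in some of $R$ blocks of noise, and the algorithm computes the OR of the planting pattern. By Lemma~\ref{lem:dual}, a character that notices a planted record is destroyed by the noise around it. The algorithm therefore yields a low-degree approximation to OR, in the spirit of Razborov's polynomial method for disjointness~\cite{raz}.

\subsection{Two Pass Algorithm}

Fix $T>0$, put $K=2\Phi$, and let $\psi$ and $\nu$ be as in Definition~\ref{def:phi}. Let $\theta$ be the sum of a Poisson process with intensity $\nu$, each point taken with a random sign. Then $\E\,e(\theta(x))=\exp(-\psi(x))$, so
\begin{equation}\label{eq:b}
b(x):=\E\sin^2\pi\theta(x)=\tfrac12\big(1-\exp(-\psi(x))\big).
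\end{equation}
Thus $b(x)\ge0.316$ for heavy $x$, and $b(x)\le Kw_T(x)/2$ for all $x$. By Carath\'eodory's theorem, there is a distribution $\nu_T$ on at most $|\calD|+1$ elements of $\Theta$ with the same function $b$. A sample from $\nu_T$ is described by $O(k\ell)$ bits.

\begin{algorithm}[h]
\begin{algorithmic}[1]
\For{each of $O(\ell)$ independent repetitions}
\State Draw $\theta\sim\nu_T$, a pairwise independent hash $h$ with at least $250KB$ values, and pairwise independent signs $r_i$
\State On update $(i,j,a)$ with $i\in I$, add $r_i\theta_j(a)$ modulo $1$ to the counter $Y_{h(i)}$
\EndFor
\State \Return the first $100KB$ keys $i\in I$ whose average value of $\sin^2\pi Y_{h(i)}$ exceeds $0.12$
\end{algorithmic}
\caption{Heavy keys in $I\subseteq[n]$, with threshold $T$ and budget $B\ge1$.}\label{alg:heavy}
\end{algorithm}

\begin{lemma}\label{lem:heavy}
Algorithm~\ref{alg:heavy} uses $O((\Phi B+k)\ell^2)$ bits. If $\sum_{i\in I}g(x_i)\le BT$, then with probability $1-(nM)^{-c}$, for any desired constant $c$, it returns every $i\in I$ with $g(x_i)\ge T$.
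\end{lemma}
\begin{proof}
We have $\sum_{i\in I}b(x_i)\le K(B+1)/2\le KB$. Represent phases in $[-\frac12,\frac12]$, where $t^2\le\frac14\sin^2\pi t$. Then $Y_{h(i)}=r_i\theta(x_i)+N_i$ modulo $1$, where $N_i$ is the signed sum over the other keys in the bucket. Pairwise independence gives
\[ \E\sin^2\pi N_i\le\pi^2\,\E N_i^2\le\frac{\pi^2}{250KB}\cdot\frac{KB}4<0.01 . \]
By the triangle inequality, $(\E\sin^2\pi Y_{h(i)})^{1/2}$ is within $0.1$ of $\sqrt{b(x_i)}$. So $\E\sin^2\pi Y_{h(i)}$ exceeds $0.2$ if $x_i$ is heavy, and is at most $0.04$ if $b(x_i)\le0.01$. By Hoeffding's inequality, with high probability all heavy keys pass the test and all keys that pass have $b(x_i)>0.01$. There are at most $100KB$ such keys.

Rounding each $\theta_j(a)$ to a multiple of $1/(1000nk)$ changes each statistic by less than $0.004$. Hence $O(\ell)$ bits per counter suffice.
\end{proof}

\begin{proposition}\label{prop:upper}
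Part 1 of Theorem~\ref{thm:bounds} holds.
\end{proposition}
\begin{proof}
We subsample as in~\cite{iw}. Write $g_i=g(x_i)$, $G=g(X)$, and $L=\lceil\log_2 2nM\rceil$. Using one pairwise independent hash, form sets $I_0\supseteq\dots\supseteq I_L$ with $\Pr[i\in I_t]=2^{-t}$. In the first pass, run Algorithm~\ref{alg:heavy} on each $I_t$ with each power of two $T\in[1,M]$ and with $B=128000(L+1)/\epsilon^2$. In the second pass, store the records of all returned keys. This takes $O(k\Phi\epsilon^{-2}\ell^5)$ bits.

For each power of two $\Gamma\in[\frac12,2nM]$ and each $i$ with $g_i>0$, define
\[ t(i)=\max\Big\{0,\Big\lfloor\log_2\frac{\epsilon^2\Gamma}{400g_i}\Big\rfloor\Big\},\qquad Z_\Gamma=\sum_{i:\ i\in I_{t(i)}}2^{t(i)}g_i . \]
Let $\hat Z_\Gamma\le Z_\Gamma$ be the same sum over the stored keys. Output $\hat Z_\Gamma$ for the largest $\Gamma$ with $\hat Z_\Gamma\ge\Gamma$, or $0$ if there is none. This is correct if $G=0$, so assume $G\ge1$.

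We have $\E Z_\Gamma=G$ and $\operatorname{Var}Z_\Gamma\le\epsilon^2\Gamma G/400$. By Chebyshev's inequality, except with probability $0.03$, we have $Z_\Gamma<\Gamma$ for all $\Gamma\ge2G$ and $|Z_\Gamma-G|\le\epsilon G$ for all $\Gamma\in(G/4,2G)$. By Markov's inequality, except with probability $0.05$, we have $\sum_{i\in I_t}g_i\le20(L+1)2^{-t}G$ for all $t$.

Let $\Gamma>G/4$, let $i$ contribute to $Z_\Gamma$, and let $T$ be the power of two with $T\le g_i<2T$. Then $2^{-t(i)}\le800g_i/(\epsilon^2\Gamma)\le6400T/(\epsilon^2G)$, so the total weight of $I_{t(i)}$ is at most $BT$. By Lemma~\ref{lem:heavy}, except with probability $0.01$, all such keys are stored, and $\hat Z_\Gamma=Z_\Gamma$ for all $\Gamma>G/4$. The value $\Gamma\in(G/4,G/2]$ then satisfies $\hat Z_\Gamma\ge\Gamma$. Thus the selected $\Gamma$ lies in $(G/4,2G)$, and the output is within $\epsilon G$ of $G$.
\end{proof}

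\subsection{Streaming Algorithms Are Combinations of Characters}

A \emph{character} on tables is a function $\chi(X)=e\big(\sum_i\theta^{(i)}(x_i)\big)$ with $\theta^{(1)},\dots,\theta^{(n)}\in\Theta$. The \emph{weight} of a linear combination is the sum of the absolute values of its coefficients.

The \emph{split order} is the following random order. Choose independent uniform sets $S_1,\dots,S_k\subseteq[n]$. For $j=1,\dots,k$, present the entries of column $j$ with keys in $S_j$ and then those with keys outside $S_j$, each run in increasing order.

\begin{theorem}[Structure Theorem]\label{thm:structure}
Let $f(X)$ be the probability that a $p$-pass, $s$-bit algorithm accepts the table $X$ in split order. Let $\pi_1,\dots,\pi_k$ be distributions on $\{0,\dots,M\}$, and let $0<\delta\le1/2$. There is a linear combination $\tilde f$ of characters, of weight at most
\[ \exp\big((C\ell)^k(ps+\log(1/\delta))\big), \]
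with the following property. If $X$ is any random table whose $j$th column has a density of $L^4(\pi_j^n)$ norm at most $2$ with respect to $\pi_j^n$, for every $j$, then $\E|f(X)-\tilde f(X)|\le\delta$.
\end{theorem}

Nothing is assumed about the dependence between the columns of $X$. If the algorithm is undefined on some tables, we extend it arbitrarily.

We first handle one column. Call $F:\Omega^n\to\mathbb C$ a \emph{split function} if $F(z)=\E_S[F_S(z_S)F'_S(z_{S^c})]$, where $S\subseteq[n]$ is uniform and $|F_S|,|F'_S|\le1$. A \emph{phase product} is a function $\prod_i\omega_i(z_i)$ with $|\omega_i|\equiv1$.

\begin{lemma}\label{lem:split}
Let $\pi$ be a distribution on a set $\Omega$ of size $d$, let $F$ be a split function, and let $0<\delta\le1/2$. There is a combination $\tilde F$ of phase products, of weight at most $\delta^{-10A}$, with $\|F-\tilde F\|_{L^{4/3}(\pi^n)}\le\delta$. Here $A$ is as in Theorem~\ref{thm:product}.
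\end{lemma}
\begin{proof}
We may assume that $\pi$ has full support. Put $W=\delta^{-10A}$. The combinations of weight at most $W$ form a compact convex set. If the lemma fails, the Hahn--Banach theorem gives a function $D$ with $\|D\|_4=1$ and
\[ |\langle F,D\rangle|>\delta+W\max_\omega|\langle\omega,D\rangle| , \]
where $\omega$ ranges over phase products. Since $|\langle F,D\rangle|\le1$, the maximum is less than $1/W$.

View $D$ as a vector in $L^2(\pi)^{\otimes n}$, of norm at most $1$. For each $S$, the number $|\langle F_S\otimes F'_S,D\rangle|$ is at most the top singular value of $D$ across $S$, and so at most $\tr((\rho^D_S)^2)^{1/4}$. Jensen's inequality gives $\mathsf P(D)\ge\delta^4$. Applied to $D/\|D\|_2$, Theorem~\ref{thm:product} gives a product function $\phi$ with $\|\phi\|_2=1$ and
\[ |\langle\phi,D\rangle|^2\ge\|D\|_2^{2-4A}(\mathsf P(D)/2)^A\ge\delta^{5A}. \]
After a small perturbation, $\phi$ vanishes nowhere and $|\langle\phi,D\rangle|\ge\gamma:=\delta^{3A}$.

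It remains to make $\phi$ unimodular. Write $\phi=\exp(v)\,\omega$, where $\omega$ is a phase product and $v(z)=\sum_iv_i(z_i)$ is real. Define $a$ by $\exp(-a/2)=\gamma/2$, and set $\phi'=\exp(a-|v-a|)\,\omega$. Then $|\phi-\phi'|\le|\phi|\mathbf 1[v>a]$, and $\Pr[v>a]\le\exp(-2a)$ by Markov's inequality. H\"older's inequality gives
\[ |\langle\phi-\phi',D\rangle|\le\|\phi\|_2\,\|D\|_4\Pr[v>a]^{1/4}\le\gamma/2 . \]
If $t$ is a standard Cauchy variable, then $\exp(-|v-a|)=\E_t\exp(\sqrt{-1}\,t(v-a))$. So $\phi'$ is $\exp(a)$ times an average of phase products. One of them has correlation with $D$ at least $\exp(-a)\gamma/2=\gamma^3/8\ge1/W$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The conclusion is preserved under averaging, so fix the algorithm's random bits. Let $\tau$ list the memory states at the end of each of the $2k$ runs in each pass. There are at most $2^{2kps}$ such transcripts. An execution has transcript $\tau$ exactly when each run, in each pass, takes the state listed before it to the state listed after it. This is a conjunction of one condition for each run. The sets $S_j$ are independent, so
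\[ f(X)=\sum_{\tau\text{ accepting}}\ \prod_{j=1}^kF_{\tau,j}(\text{column $j$ of }X), \]
where each $F_{\tau,j}$ is a split function.

Let $\beta=10A=O(\ell)$, and put $\delta_1=\delta2^{-2kps}/(2k)$, $W_j=\delta_j^{-\beta}$, and $\delta_{j+1}=\delta_j/W_j$. Fix $\tau$ and drop it from the notation. By Lemma~\ref{lem:split}, approximate $F_j$ within $\delta_j$ in $L^{4/3}(\pi_j^n)$ by a combination $\tilde F_j$ of weight at most $W_j$. Then $|\tilde F_j|\le W_j$ everywhere, and H\"older's inequality gives $\E|F_j-\tilde F_j|\le2\delta_j$ on any admissible $X$. Replacing the factors in order, and using $|F_j|\le1$, we get
\[ \E\Big|\prod_jF_j-\prod_j\tilde F_j\Big|\le\sum_{j=1}^kW_1\cdots W_{j-1}\cdot2\delta_j=2k\delta_1=\delta2^{-2kps}. \]
A product of phase products, one for each column, is a character times a constant of modulus one. So $\prod_j\tilde F_j$ is a combination of characters of weight at most $W_1\cdots W_k\le\delta_1^{-(1+\beta)^k}$. Summing over $\tau$ completes the proof.
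\end{proof}

\subsection{Multi-Pass Lower Bound}

\begin{proposition}\label{prop:lower}
Let $T>0$ and $\alpha\ge1$. Suppose a $p$-pass, $s$-bit algorithm, reading $X$ in split order, distinguishes $g(X)\ge T$ from $g(X)<T/\alpha^2$ with probability at least $2/3$. Then $ps\ge(\Phi_T/\alpha^2)^{1/4}/(C\ell)^k$.
\end{proposition}
\begin{proof}
Put $K=\Phi_T/2$ and $\kappa=K/(100\alpha^2)$, so that $\kappa\le n/100$. We may assume that $\kappa$ exceeds a large constant. Take $\eta$ and $\lambda$ from Lemma~\ref{lem:dual}.

\paragraph{The hard inputs.}
Define the noise distribution $\mu$ by $\mu(x)=\kappa\lambda(x)/n$ for light $x\ne\mathbf 0$, with the remaining mass on $\mathbf 0$. Since $w_T\ge1/n$ and $w_T\ge g/T$,
\begin{equation}\label{eq:noise}
\mu(\mathbf 0)\ge\tfrac12,\qquad n\,\E_\mu g\le\frac T{100\alpha^2},\qquad \E_\eta c_\theta\le\frac n\kappa\,\E_\mu c_\theta\ \text{ for all }\theta\in\Theta .
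\end{equation}
Let $c=\min\{1/3,\,c_0/44\}$ and $R=\lfloor c\sqrt\kappa\rfloor$. Fix $R$ disjoint blocks of $m=\lfloor n/R\rfloor\ge n/(2R)$ keys each. For $y\in\{0,1\}^R$, generate a table $X_y$ as follows. Draw all $n$ rows independently from $\mu$. Then, in each block $b$ with $y_b=1$, replace a uniformly random row by a sample from $\eta$.

If $y\ne0$, then $g(X_y)\ge T$. If $y=0$, then $g(X_y)<T/\alpha^2$ with probability at least $0.99$. Let $f$ be the probability that the algorithm reports $g(X)\ge T$. We conclude that $\E f(X_y)$ is within $1/3+0.01$ of $\mathrm{OR}(y)$.

\paragraph{The columns are nearly unchanged.}
Let $\mu_j$ and $\eta_j$ be the $j$th marginals. For $a\ne0$, apply~\eqref{eq:noise} to the $\theta$ that has $\theta_j(a)=1/2$ and all other values zero. This gives $\eta_j(a)\le(n/\kappa)\mu_j(a)$. The same bound holds for $a=0$, since $\mu_j(0)\geq1/2$.

With respect to $\mu_j^n$, the density of column $j$ of $X_y$ is a product of independent factors, one for each block $b$ with $y_b=1$. Each factor has the form
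\[ Y=\sum_{i\in b}Y_i,\qquad Y_i=\frac{\eta_j(x_{ij})}{m\,\mu_j(x_{ij})}. \]
The $Y_i$ are independent and lie in $[0,\sigma]$ with $\sigma=2R/\kappa$, and $\E Y=1$. Hence, for integers $r\geq1$,
\[ \E Y^{r+1}\le\sum_i\E[Y_i]\,\E(Y-Y_i+\sigma)^r\le(\|Y\|_r+\sigma)^r . \]
So $\|Y\|_{r+1}\le\|Y\|_r+\sigma$, and $\|Y\|_4\le1+3\sigma$. The density therefore has $L^4$ norm at most $(1+6R/\kappa)^R\le\exp(6c^2)\le2$.

Apply Theorem~\ref{thm:structure} with $\pi_j=\mu_j$ and $\delta=0.01$. It gives a single combination $\tilde f$ of characters, of weight at most $W=\exp(O((C\ell)^kps))$, such that $|\E f(X_y)-\E\tilde f(X_y)|\le0.01$ for every $y$.

\paragraph{Characters barely notice a planted record.}
Fix a character $\chi(X)=\prod_i\chi_i(x_i)$, where $\chi_i=e(\theta^{(i)})$ and so $\chi_i(\mathbf 0)=1$. Put $a_i=\E_\mu\chi_i$ and $v_i=\E_\mu|1-\chi_i|^2\le2$. For independent $x,x'\sim\mu$,
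\[ 1-|a_i|^2=\tfrac12\E|\chi_i(x)-\chi_i(x')|^2\ge\mu(\mathbf 0)v_i\ge v_i/2, \]
so $|a_i|\le\exp(-v_i/4)$. Since $|1-\chi_i|^2=2c_{\theta^{(i)}}$, inequality~\eqref{eq:noise} gives
\[ |\E_\eta\chi_i-a_i|\le\sqrt{nv_i/\kappa}+\sqrt{v_i}\le2\sqrt{nv_i/\kappa}. \]
The blocks are independent, so $\E\chi(X_y)=u_0\prod_{b=1}^R(u_b+y_b\Delta_b)$. Here $u_0$ accounts for the keys outside the blocks, $|u_0|,|u_b|\le1$, and
\[ \Delta_b=\frac1m\sum_{i\in b}(\E_\eta\chi_i-a_i)\prod_{i'\in b\setminus\{i\}}a_{i'} . \]
With $V=\sum_{i\in b}v_i$, the Cauchy--Schwarz inequality gives
\[ |\Delta_b|\le2\sqrt{\frac{nV}{\kappa m}}\,\exp\Big(-\frac{V-2}4\Big)\le2\sqrt{\frac{2n}{\kappa m}}\le\zeta:=4\sqrt{R/\kappa}, \]
because the middle expression in $V$ is largest at $V=2$.

\paragraph{The polynomial.}
Let $t=\lceil\max\{22c\sqrt R,\ \log_2(100W)\}\rceil$, and note that $R\zeta\le4c\sqrt R$. For $r>t$, the degree-$r$ part of the multilinear polynomial $y\mapsto\E\chi(X_y)$ is bounded on the cube by
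\[ \binom Rr\zeta^r\le(2.72\,R\zeta/r)^r\le2^{-r}. \]
So deleting all terms of degree above $t$ changes $\E\tilde f(X_y)$ by at most $W2^{-t}\le0.01$. The real part of what remains is within $1/3+0.03<0.4$ of OR. By Theorem~\ref{thm:ns}, $t\ge c_0\sqrt R$. Since $22c\le c_0/2$ and $R$ is large, this forces $\log W=\Omega(\sqrt R)=\Omega(\kappa^{1/4})$. The proposition follows after increasing $C$.
\end{proof}

\subsection{Zero-One Law Proofs}

\begin{proof}[Proof of Theorems~\ref{thm:bounds} and~\ref{thm:law}]
Part 1 of Theorem~\ref{thm:bounds} is Proposition~\ref{prop:upper}. For part 2, comparing an $\alpha$-approximation with $T/\alpha$ distinguishes $g(X)\ge T$ from $g(X)<T/\alpha^2$. So Proposition~\ref{prop:lower} applies for every $T$. In Theorem~\ref{thm:law}, the implication $1\Rightarrow2$ is part 1, $2\Rightarrow3$ is immediate, and $3\Rightarrow1$ is part 2.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:relation}]
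Let $g$ be the indicator of $\calD\setminus P$. If some $q\notin P$ has $[q]$ in the span, then $\Phi_1=\Omega(n)$ by Proposition~\ref{prop:short}. Apply Proposition~\ref{prop:lower} with $T=\alpha=1$.

Otherwise, consider the quotient of $\Z^{kM}$ by the span. It is a finitely generated abelian group, so for each $q\in\calD\setminus P$ there is a $\theta_q\in\Theta$ of finite order that vanishes on $P$ but not at $q$. Maintain $\sum_{i\in I_t}\theta_q(x_i)$ for every $q$ and for $O(\log n)$ pairwise independent subsamples $I_t$ of rates $2^{-t}$, obtained from one hash function. If all rows lie in $P$, all these sums vanish. If not, then with constant probability some $I_t$ contains exactly one row outside $P$, and one sum is nonzero. Repeat a constant number of times.
\end{proof}

\section{Special Cases and the Role of Order}\label{sec:special}

\subsection{Two Columns}

\begin{proposition}\label{prop:two}
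For $k=2$, the value $\Phi_T$ is unchanged if $\psi$ ranges over the functions $\|A(x)-B(y)\|^2$, where $A$ and $B$ map into a Hilbert space and $A(0)=B(0)=0$.
\end{proposition}
\begin{proof}
A L\'evy exponent has this form in $L^2(\nu)$, with $A(x)=(e(\theta_1(x))-1)/\sqrt2$ and $B(y)=(e(-\theta_2(y))-1)/\sqrt2$. Conversely, given $A$ and $B$, let $\xi$ be a standard Gaussian vector in their real span. Take $\theta_1(x)=t\langle\xi,A(x)\rangle$ and $\theta_2(y)=-t\langle\xi,B(y)\rangle$. Then $\E c_\theta(x,y)/(2\pi^2t^2)\to\|A(x)-B(y)\|^2$ as $t\to0$.
\end{proof}

To relate our model to that of~\cite{bcwy}, we note that one-variable turnstile sums reduce to the case $k=2$. Let $h:\{-M,\dots,M\}\to\{0\}\cup[1,M]$ with $h(0)=0$. Define $\Phi^+$ as in Definition~\ref{def:phi}, using only the maps $x\mapsto\theta x$ with $\theta\in\R/\Z$.

\begin{proposition}
Theorem~\ref{thm:bounds} holds with $k=2$ and $\Phi^+$ in place of $\Phi$ for approximating $\sum_ih(f_i)$ on turnstile streams whose frequencies stay in $[-nM,nM]$ and end in $[-M,M]$.
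\end{proposition}
\begin{proof}
The algorithm is unchanged, except that $\theta$ is rounded to a multiple of $1/(1000nM)$. For the lower bound, let $g(a,b)=h(a-b)$ for $|a|,|b|\le nM$ and $|a-b|\le M$. A stream for a table becomes a turnstile stream that adds $a$ and subtracts $b$. It suffices to show that $\Phi_T^+\le100K$ whenever $K$ is feasible for $g$ at threshold $T$. As $\Phi^+\le n$, assume $K\le n/100$.

By~\eqref{eq:b}, $1-\exp(-\psi)$ is the L\'evy exponent of a probability measure. Write it as $\|A(a)-B(b)\|^2$ as above, so that $\|A(a)-A(b)\|^2\le2$ always. Since $g(b,b)=0$, we have $\|A(b)-B(b)\|\le\sqrt{K/n}\le0.1$. Let $\psi^+(x)$ be the average of $\|A(a)-A(a-x)\|^2$ over $a$ modulo $2nM+1$. By Parseval's identity, $\psi^+$ is a L\'evy exponent of the restricted kind. For $|x|\le M$, at most a $1/(2n)$ fraction of the terms wrap around. Hence $\psi^+\le5Kw_T$ on light values and $\psi^+\ge0.4$ on heavy values.
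\end{proof}

\subsection{Group Products}

Fix a finite group $H$, and label its elements with nonzero values. Let $\calD=\{\mathbf 0\}\cup H^3$, and let $P$ consist of $\mathbf 0$ and the triples with $xyz=1$. Suppose $\theta$ vanishes on $P$, and put $t(z)=-\theta_3(z^{-1})$. Then $\theta_1(x)+\theta_2(y)=t(xy)$. It follows that $\varphi=t-t(1)$ is a homomorphism $H\to\R/\Z$ and that $\theta(x,y,z)=\varphi(xyz)$.

If $H$ is nonabelian, every such $\theta$ therefore vanishes at $q=(z,1,1)$, where $z\ne1$ is a commutator. So $[q]$ lies in the integer span of $P$, and Corollary~\ref{cor:relation} gives $ps=\Omega(n^{1/4}/\log^3n)$.

Two players, by contrast, need only $O(\log n)$ bits under any division of the entries. A player who holds a whole row checks it alone. A player who holds two entries of a row computes the forced third entry. The players then test the forced entries and the actual ones for equality.

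\subsection{Two Runs per Column Are Necessary}

If each column is a single increasing run, then the lower bound is false and a nonabelian sketch beats all linear ones. The example adapts the 123 game of Watts, Harrow, Kanwar, and Natarajan~\cite{whkn}. Let $k=6$, and let $\calD$ consist of $\mathbf 0$ and
\[ u_1=111111,\ \ u_2=222222,\ \ u_3=333333,\ \ v_1=123123,\ \ v_2=231312,\ \ v_3=312231 . \]

\begin{proposition}
Deciding whether some row equals $u_3$ takes $O(\log n)$ bits in one pass if each column arrives in increasing order of keys. It requires $ps=\Omega(n^{1/4}/\log^6n)$ in split order.
\end{proposition}
\begin{proof}
We have $[u_3]=[v_1]+[v_2]+[v_3]-[u_1]-[u_2]$, so Propositions~\ref{prop:short} and~\ref{prop:lower} give the lower bound.

For the algorithm, let $\sigma_0=\mathrm{Id}$, let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and put $U(x)=\sigma_{x_1}\otimes\dots\otimes\sigma_{x_6}$. Any two of the six nonempty records differ in an even number of places, so their matrices are commuting involutions. The columns of $(v_1,v_2,v_3)$ are the six permutations of $123$. Therefore $U(v_1)U(v_2)U(v_3)=\mathrm{Id}$, whereas $U(u_1)U(u_2)U(u_3)=-\mathrm{Id}$.

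Let $\Lambda$ be the group generated by $U(u_1),U(u_2),U(v_1),U(v_2)$. No product of a nonempty subset of these generators is a scalar, so $-\mathrm{Id}\notin\Lambda$. Thus $U(u_3)\in-\Lambda$, and the matrices of all other records lie in $\Lambda$.

For a set $I$ of keys, keep for each column $j$ the ordered product of $\sigma_{x_{ij}}$ over $i\in I$. This takes $O(1)$ bits. The tensor product of the six results is $\prod_{i\in I}U(x_i)$, which reveals the parity of the number of rows $u_3$ in $I$. Subsample as in the proof of Corollary~\ref{cor:relation}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{akmvv} A.~Abdullah, R.~Kumar, A.~McGregor, S.~Vassilvitskii, and S.~Venkatasubramanian. Sketching, embedding and dimensionality reduction in information theoretic spaces. AISTATS 2016.
\bibitem{ams} N.~Alon, Y.~Matias, and M.~Szegedy. The space complexity of approximating the frequency moments. STOC 1996.
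\bibitem{ajp} A.~Andoni, T.~S. Jayram, and M.~P\u{a}tra\c{s}cu. Lower bounds for edit distance and product metrics via Poincar\'e-type inequalities. SODA 2010.
\bibitem{akr} A.~Andoni, R.~Krauthgamer, and I.~Razenshteyn. Sketching and embedding are equivalent for norms. STOC 2015.
\bibitem{bjw} J.~Beckey, F.~G. Jeronimo, and P.~Wu. An optimal analysis of the product test. arXiv:2607.21477.
\bibitem{bklm} A.~Bhangale, S.~Khot, Y.~P. Liu, and D.~Minzer. On approximability of satisfiable $k$-CSPs: VI. arXiv:2411.15133.
\bibitem{bc} V.~Braverman and S.~R. Chestnut. Universal sketches for the frequency negative moments and other decreasing streaming sums. arXiv:1408.5096.
\bibitem{bcwy} V.~Braverman, S.~R. Chestnut, D.~P. Woodruff, and L.~F. Yang. Streaming space complexity of nearly all functions of one variable on frequency vectors. PODS 2016.
\bibitem{bo} V.~Braverman and R.~Ostrovsky. Zero-one frequency laws. STOC 2010.
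\bibitem{ccf} M.~Charikar, K.~Chen, and M.~Farach-Colton. Finding frequent items in data streams. ICALP 2002.
\bibitem{gi} S.~Guha and P.~Indyk. Characterizing sketchable distances. Open problem 5, IITK Workshop on Algorithms for Data Streams, 2006.
\bibitem{gim} S.~Guha, P.~Indyk, and A.~McGregor. Sketching information divergences. COLT 2007.
\bibitem{hm} A.~W. Harrow and A.~Montanaro. Testing product states, quantum Merlin-Arthur games and tensor optimization. J. ACM, 2013.
\bibitem{hly} K.~Hosseini, S.~Lovett, and G.~Yaroslavtsev. Optimality of linear sketching under modular updates. arXiv:1809.09063.
\bibitem{iw} P.~Indyk and D.~P. Woodruff. Optimal approximations of the frequency moments of data streams. STOC 2005.
\bibitem{jly} C.~Jiang, Y.~Liu, and H.~Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. Preprint, 2026.
\bibitem{kp} J.~Kallaugher and E.~Price. Separations and equivalences between turnstile streaming and linear sketching. arXiv:1905.02358.
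\bibitem{lnw} Y.~Li, H.~L. Nguyen, and D.~P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. STOC 2014.
\bibitem{ns} N.~Nisan and M.~Szegedy. On the degree of Boolean functions as real polynomials. Computational Complexity, 1994.
\bibitem{pw} S.~Pettie and D.~Wang. A unified construction of streaming sketches via the L\'evy-Khintchine representation theorem. arXiv:2410.17426.
\bibitem{raz} A.~A. Razborov. Quantum communication complexity of symmetric predicates. Izvestiya: Mathematics, 2003.
\bibitem{whkn} A.~Bene Watts, A.~W. Harrow, G.~Kanwar, and A.~Natarajan. Algorithms, bounds, and strategies for entangled XOR games. arXiv:1801.00821.
\end{thebibliography}

\appendix

\section{An Inverse Theorem for the Product Test}\label{app:product}

We prove Theorem~\ref{thm:product} by projecting away one tensor factor at a time. Bhangale, Khot, Liu, and Minzer~\cite{bklm} argue this way when $\mathsf P$ is close to $1$, using a bound of $2/3$ on the off-diagonal terms below. The new step is a dichotomy that works for all values of $\mathsf P$. Either some projection increases $\mathsf P$ by a constant factor at polynomial cost, or the bound of $2/3$ holds \emph{relative to} $\mathsf P$.

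Let $\mathrm{SW}_S$ exchange the factors in $S$ between two copies of the space. Then $\Pi=\E_S\mathrm{SW}_S=\bigotimes_i\frac12(\mathrm{Id}+\mathrm{SW}_i)$ is an orthogonal projection. Put
\[ \mathsf Q(u,w)=\|\Pi(u\otimes w)\|^2=\E_S\tr(\rho^u_S\rho^w_S), \]
so that $\mathsf P(u)=\mathsf Q(u,u)$. We use three facts.
\begin{enumerate}
\item[(a)] $\mathsf Q(u,w)\le\sqrt{\mathsf P(u)\mathsf P(w)}$, by the Cauchy--Schwarz inequality.
\item[(b)] For $z$ uniform on the unit circle, $\E_z\mathsf P(u+zw)=\mathsf P(u)+4\mathsf Q(u,w)+\mathsf P(w)$. Indeed, $\Pi$ absorbs the swap of all factors, so $\Pi(u\otimes w)=\Pi(w\otimes u)$. Now expand $\Pi((u+zw)^{\otimes2})$ in powers of $z$.
\item[(c)] If $u=\sum_ae_a\otimes u_a$ with the $e_a$ orthonormal in the first factor, then $\mathsf P(u)=\sum_{a,b}\mathsf Q(u_a,u_b)$. Indeed, $S$ and $S^c$ contribute equally to $\mathsf P(u)$, so we may assume $1\notin S$. Then $\rho^u_S=\sum_a\rho^{u_a}_S$.
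\end{enumerate}

Set $\tau=(24nd^2)^{-2}$ and $A=\lceil\ln(1/\tau)/\ln1.1\rceil$. Then $A\ge6$ and $A=O(\log(nd))$. Say that a unit vector $u$ \emph{projects to} a unit vector $w$ \emph{with probability} $q>0$ if contracting the first factor of $u$ with some unit vector gives $\sqrt q\,w$.

\begin{lemma}\label{lem:step}
Every unit vector $u$ with between $1$ and $n$ factors projects to some $w$ with a probability $q$ such that
\[ q\,\mathsf P(w)^A\ge\big((1-\tfrac1{2n})\mathsf P(u)\big)^A . \]
\end{lemma}
\begin{proof}
Write $P=\mathsf P(u)>0$. We may assume that every projection has $q\,\mathsf P(w)^A<P^A$, that is,
\begin{equation}\label{eq:nogain}
\mathsf P(w)<Pq^{-1/A}.
\end{equation}
Take a singular value decomposition $u=\sum_a\sqrt{\delta_a}\,e_a\otimes w_a$, where $\delta_0\ge\delta_1\ge\dots>0$ sum to $1$ and there are at most $d$ terms. A unit vector $w=\sum_ac_aw_a$ is a projection of $u$ with probability $q=(\sum_a|c_a|^2/\delta_a)^{-1}$. To see this, contract with the unit vector $\sqrt q\sum_a\bar c_a\delta_a^{-1/2}e_a$.

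Call $a$ \emph{large} if $\delta_a\ge\tau$, and \emph{small} otherwise. The index $0$ is large. A unit vector in the span of the large $w_a$ has $q\ge\tau$, so~\eqref{eq:nogain} bounds its $\mathsf P$ by $P\tau^{-1/A}\le1.1P$. For distinct large $a$ and $b$, apply this to $(w_a+zw_b)/\sqrt2$. By (a) and (b),
\[ 6\,\mathsf Q(w_a,w_b)\le\mathsf P(w_a)+4\mathsf Q(w_a,w_b)+\mathsf P(w_b)\le4\cdot1.1P . \]

For every $a$, inequality~\eqref{eq:nogain} gives $\mathsf P(w_a)\le P/\delta_a$. By (a), $\delta_a\delta_b\mathsf Q(w_a,w_b)\le P\sqrt{\delta_a\delta_b}$. By (c), $P=\sum_{a,b}\delta_a\delta_b\mathsf Q(w_a,w_b)$, and the terms with a small index contribute at most $d^2\sqrt\tau P=P/(24n)$. Therefore
\[ P-\frac P{24n}\le\delta_0^2\,\mathsf P(w_0)+1.1P\Big(\sum_{a\ge1}\delta_a^2+\frac23\sum_{a\ne b}\delta_a\delta_b\Big). \]
Let $\sigma=\sum_{a\ge1}\delta_a^2$. Then $\sigma\le\delta_0(1-\delta_0)\le(1-\delta_0^2)/2$. The expression in parentheses equals $\frac23(1-\delta_0^2)+\frac\sigma3$, which is at most $\frac56(1-\delta_0^2)$. Since $1.1\cdot\frac56=\frac{11}{12}$, rearranging gives
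\[ \frac{\delta_0^2\,\mathsf P(w_0)}P\ge\frac{1+11\delta_0^2}{12}-\frac1{24n}\ge\Big(1-\frac1{2n}\Big)\frac{1+11\delta_0^2}{12}. \]
By the AM--GM inequality, $(\delta_0^{-2}+11)/12\ge\delta_0^{-1/6}$. So $\mathsf P(w_0)\ge(1-\frac1{2n})\delta_0^{-1/6}P$. As $A\ge6$, the projection to $w_0$, which has probability $\delta_0$, satisfies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Apply Lemma~\ref{lem:step} $n$ times, contracting with unit vectors $\phi_1,\dots,\phi_n$ at probabilities $q_1,\dots,q_n$. What remains is a scalar of modulus one, for which $\mathsf P=1$. Hence
\[ |\langle u,\phi_1\otimes\dots\otimes\phi_n\rangle|^2=q_1\cdots q_n\ge\big(1-\tfrac1{2n}\big)^{nA}\,\mathsf P(u)^A\ge(\mathsf P(u)/2)^A . \qedhere \]
\end{proof}

\end{document}
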